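# Partial data on disjoint sets for the Calderón problem in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Calderón problem in dimension $n\ge3$ when voltages are applied on one open part of the boundary and currents are measured on another, possibly far away. For the ball we find exactly which pairs of sets suffice. If one of the sets has $C^1$ boundary, the data determine every bounded potential if and only if no hyperplane strictly separates the closures of the two sets. When such a hyperplane exists, uniqueness fails even for smooth conductivities close to a constant. In an arbitrary smooth domain, four small disjoint patches in a row suffice, provided the potential is known just under them. The proofs use complex geometrical optics solutions with poles on the boundary.

## 1. Introduction

In electrical impedance tomography one tries to find the conductivity of a body from voltages and currents on its surface. The mathematical question goes back to Calderón [C]. With measurements on the whole boundary, uniqueness was proved in [SU] for $n\ge3$, and in [N], [AP], [Bu] for $n=2$.

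Suppose now that voltages are supported in a set $\Gamma_D$ and currents are read on a set $\Gamma_N$. For $n\ge3$, uniqueness was obtained under geometric conditions in [BuU], [KSU], [Is], [KS]. In two dimensions, [IUY1] treats the case where $\Gamma_N$ is slightly larger than the complement of $\Gamma_D$, and [IUY2] allows any open set $\Gamma_D=\Gamma_N$. Recent preprints settle the case $\Gamma_D=\Gamma_N$ for smooth conductivities when $n\ge3$ [O], for bounded potentials [CFKU], and for bounded planar conductivities [Ha]. In all these results the two sets overlap.

For disjoint sets the data miss the diagonal of the Dirichlet-to-Neumann kernel, so even boundary determination is unavailable. In the plane, uniqueness holds when each set consists of two arcs and the four arcs alternate [IUY3]. For the wave equation see [LO]. Daudé, Kamran and Nicoleau [DKN1], [DKN2] found a gauge invariance of the anisotropic problem, and counterexamples on warped products with the two sets on different boundary components. For $n\ge3$ we know of no earlier uniqueness theorem for sets at positive distance, unless the coefficient is analytic or is known on a region joining them.

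We turn to the statements. Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a bounded connected domain with smooth boundary. Call $q\in L^\infty(\Omega;\mathbb C)$ *admissible* if zero is not a Dirichlet eigenvalue of $\Delta+q$. Put $\Lambda_qf=\partial_\nu u$, where $(\Delta+q)u=0$ and $u|_{\partial\Omega}=f$. Given nonempty open sets $\Gamma_D,\Gamma_N\subset\partial\Omega$, we consider the condition
$$
\Lambda_{q_1}f=\Lambda_{q_2}f\ \text{ on }\Gamma_N\qquad\text{for all }f\in C_0^\infty(\Gamma_D). \tag{1.1}
$$
We write conv for the convex hull in $\mathbb R^n$. A set with $C^1$ boundary is understood to lie locally on one side of it.

**Theorem 1.1.** *Let $\Omega$ be the unit ball.*

*(i) Assume that $\operatorname{conv}\Gamma_D\cap\operatorname{conv}\Gamma_N\ne\emptyset$, or that one of the two sets has $C^1$ boundary and $\operatorname{conv}\overline{\Gamma_D}\cap\operatorname{conv}\overline{\Gamma_N}\ne\emptyset$. Then admissible potentials satisfying (1.1) are equal.*

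*(ii) Assume that $\operatorname{conv}\overline{\Gamma_D}\cap\operatorname{conv}\overline{\Gamma_N}=\emptyset$. Then (1.1) holds for two different real admissible potentials in $C^\infty(\overline\Omega)$. They can be chosen arbitrarily small, and zero near $\overline{\Gamma_D}\cup\overline{\Gamma_N}$.*

Let $\Lambda^\gamma$ be the voltage-to-current map of the equation $\operatorname{div}(\gamma\nabla u)=0$.

**Corollary 1.1.** *In case (i), let $\gamma_1,\gamma_2\in W^{2,\infty}(\Omega)$ be strictly positive and equal on $\partial\Omega$. If $\Lambda^{\gamma_1}f=\Lambda^{\gamma_2}f$ on $\Gamma_N$ for all $f\in C_0^\infty(\Gamma_D)$, then $\gamma_1=\gamma_2$. In case (ii) this fails for two smooth conductivities that are arbitrarily close to $1$ and equal to $1$ on $\partial\Omega$.*

For example, the caps $\{x_1>\varepsilon\}$ and $\{x_1<-\varepsilon\}$ give uniqueness exactly when $\varepsilon\le0$. Thus an arbitrarily thin unmeasured band destroys uniqueness. On the other hand, four arbitrarily small caps centered on a circle, assigned alternately to $\Gamma_D$ and $\Gamma_N$, determine the potential.

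The last configuration also works in a general domain, at a small scale and with some a priori information.

**Theorem 1.2.** *Let $\Omega$ be any bounded connected smooth domain, $p\in\partial\Omega$, $e$ a unit tangent vector at $p$, and $0<\eta<1/2$. For $m=1,\dots,4$ let $U_m$ be the ball with center $p+mse$ and radius $\eta s$. Put*
$$\Gamma_D=\partial\Omega\cap(U_1\cup U_3),\qquad \Gamma_N=\partial\Omega\cap(U_2\cup U_4).$$
*There is $s_0>0$, independent of the potentials, such that the following holds for $0<s<s_0$. If real admissible potentials $q_1,q_2$ agree in each $\Omega\cap U_m$ and satisfy (1.1), then $q_1=q_2$ in $\Omega$.*

For Theorem 1.2 we prove that the local maps on $\partial\Omega\cap U_1$ agree. We then quote the preprint [CFKU, Corollary 1.6]: *on a smooth domain, the Cauchy data with $\Gamma_D=\Gamma_N$ any nonempty open set determine a bounded potential.* Theorem 1.1 does not use this result. We do not know whether the a priori assumption in Theorem 1.2 can be removed. Theorem 1.1 leaves open the case of two irregular sets whose convex hulls only touch.

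The proofs use the weights
$$
t_{ab}(x)=\log\frac{|x-b|}{|x-a|},\qquad a\in\Gamma_D,\quad b\in\Gamma_N. \tag{1.2}
$$
These are conformal images of the logarithmic weight of [KSU]. Their normal derivative vanishes on the sphere, as in the geometries of [Is] and [KS]. For each pair $(a,b)$, the data yield a kernel $K(x,y)$ on $\{t_{ab}(y)<t_{ab}(x)\}$ that solves the first equation in $x$ and the second in $y$. These kernels fit together. If no hyperplane separates the two sets, their domains cover everything off the diagonal, and $K$ has to be the Green function.

The continuation of $K$ is modeled on the cross theorems for separately analytic functions [Z]. To our knowledge, a mixed Green kernel of this kind also underlies [O]. The counterexample uses separation of variables, as in [DKN1], but in coordinates that turn two caps of one sphere into opposite faces.

Section 2 contains the weighted estimates. In Section 3 we construct the special solutions and the kernel $K$. The two theorems are proved in Sections 4 and 5.

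## 2. Carleman estimates with logarithmic weights

**Notations.** Put $L_j=\Delta+q_j$. A *solution* of $L_j$ in a relatively open subset of $\overline\Omega$ is a function that satisfies $L_ju=0$ in the interior and vanishes on the part of $\partial\Omega$ in that set. Solutions are $C^1$ up to the boundary. By unique continuation, a solution on a connected set is determined by its values on an open subset, or by its normal derivative on an open piece of $\partial\Omega$.

We write $G_j$ for the Dirichlet inverse of $L_j$ and for its symmetric kernel. Off the diagonal, $\Lambda_{q_j}$ has the continuous symmetric kernel $N_j=\part_{\nu_x}\partial_{\nu_y}G_j$. Call a pair $(A,B)$ of disjoint nonempty open subsets of $\partial\Omega$ *matched* if $N_1=N_2$ on $A\times B$. This notion is symmetric in $A$ and $B$.

Until Section 5, $\Omega$ is the unit ball. Fix $a\ne b$ in $\partial\Omega$ and let $t=t_{ab}$. A Möbius map $x\mapsto z=e^t\omega$ takes $\Omega$ to $\{z_n>0\}$, $b$ to $0$, and $a$ to $\infty$. Thus $\Omega$ is conformal to $\mathbb R\times S_+$, where $S_+=S^{n-1}\cap\{\omega_n>0\}$. Dividing functions by $|\nabla t|^{(n-2)/2}$ turns $L_j$ into
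$$
L_0+V_j,\qquad L_0=\partial_t^2+\Delta_\omega-\frac{(n-2)^2}4,\qquad V_j=\frac{q_j}{|\nabla t|^{2}}=O(e^{-2|t|}).
$$
We use the same letters for corresponding objects on the ball and on the cylinder.

Let $\|u(t)\|$ be the norm in $L^2(S_+)$. For $k\ge1$, let $E_k$ be the space of spherical harmonics of degree $k$ that are odd in $\omega_n$. Let $\Pi_k$ be the orthogonal projection onto $E_k$, and put $\mu_k=k+(n-2)/2$. On $E_k$ we have $L_0=\partial_t^2-\mu_k^2$. Denote by $R_k$ the convolution in $t$ with
$$
R_k(t)=\sum_{l\le k}\frac{\sinh(\mu_lt_+)}{\mu_l}\Pi_l-\sum_{l>k}\frac{e^{-\mu_l|t|}}{2\mu_l}\Pi_l .
$$
Both $R_k$ and its transpose $R_k'$ are right inverses of $L_0$, and
$$
R_{k-1}(t)-R_k(t)=-\frac{e^{\mu_kt}}{2\mu_k}\Pi_k. \tag{2.1}
$$

**Proposition 2.1.** *Let $\mu=\mu_k$ and $m\in\{k-1,k\}$. Then*
$$
\sup_te^{-\mu t}\|R_mg(t)\|\le\frac1{2\mu}\int e^{-\mu s}\|g(s)\|\,ds. \tag{2.2}
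$$
*If the right side is finite, then $e^{-\mu t}R_kg(t)$ tends to $0$ as $t\to-\infty$, and to $(2\mu)^{-1}\Pi_k\int e^{-\mu s}g(s)\,ds$ as $t\to+\infty$.*

*Proof.* Since $\sinh(x)/x$ increases for $x>0$, the operator $e^{-\mu t}R_m(t)$ has norm at most $1/(2\mu)$. For $m=k$ it tends to $0$ at $-\infty$ and to $\Pi_k/(2\mu)$ at $+\infty$. The limits follow by dominated convergence. $\square$

**Proposition 2.2.** *Let $u$ be a solution of $L_j$ near one end of the cylinder, growing at most exponentially. Then either $u$ decays faster than every exponential, or*
$$u=e^{\pm\mu_lt}(Y+o(1))\quad\text{for some }l\text{ and some }0\ne Y\in E_l.$$
*Both alternatives hold with first derivatives. The normal derivative of $u$ near that end determines the alternative and the leading term.*

*Proof.* Consider $t\to-\infty$, and suppose $\|u(t)\|=O(e^{\lambda t})$. Choose $\lambda'\in(\lambda+1,\lambda+2)$ different from all $\pm\mu_l$. By the Fourier transform in $t$, the operator $L_0$ is invertible on $e^{\lambda't}L^2$. Since $V_ju=O(e^{(\lambda+2)t})$, the function $u$ differs from a solution of $L_0$ by $O(e^{\lambda't})$.

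Separation of variables now shows that $u$ is a finite sum of terms $e^{\pm\mu_lt}Y$ with exponents in $[\lambda,\lambda')$, plus $O(e^{\lambda't})$. If this sum is zero, repeat with $\lambda'$ in place of $\lambda$. Elliptic estimates give the assertion on derivatives. The last assertion holds because $\partial_\nu Y\not\equiv0$ on $\partial S_+$ when $Y\neq0$. $\square$

## 3. Complex geometrical optics solutions with boundary poles

### 3.1. Construction of the solutions

Choose $k_0$ so that $\mu_{k_0}\ge\int\|V_j(t)\|_\infty\,dt$ for $j=1,2$. For $k>k_0$, $\mu=\mu_k$ and $Y\in E_k$, put
$$
u^j_Y=(I+R_kV_j)^{-1}(e^{\mu t}Y),\qquad v_Y=(I+R'_{k-1}V_1)^{-1}(e^{-\mu t}Y).
$$
The Neumann series converge by (2.2) and its version with $t$ replaced by $-t$. The function $u_Y^j$ is a solution of $L_j$, and $v_Y$ is a solution of $L_1$. Moreover,
$$
\|e^{-\mu t}u_Y^j(t)-Y\|+\|e^{\mu t}v_Y(t)-Y\|\le C\mu^{-1}\|Y\|. \tag{3.1}
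$$
By Proposition 2.1, the coefficient of $e^{\mu t}$ in $u_Y^j$ is $Y$ at $-\infty$. At $+\infty$ it is
$$
Y-\frac1{2\mu}\Pi_k\Big(Y\int V_j\,dt\Big)+O(\mu^{-2}\|Y\|). \tag{3.2}
$$

There is no other solution of $L_j$ that is $O(e^{\mu t})$ at both ends and has coefficient $Y$ at $-\infty$. Indeed, let $w$ be the difference of two such solutions. Then $w+R_kV_jw$ is a solution of $L_0$ that is $O(e^{\mu t})$, and $o(e^{\mu t})$ at $-\infty$. It therefore vanishes, and so does $w$.

We also need pointwise bounds. Sums over $Y$ will run over a real orthonormal basis of $E_k$. Elliptic estimates on balls of radius $1/\mu$ convert the bounds in (3.1) to pointwise bounds at the cost of a factor $\mu^{(n-1)/2}$. A derivative costs another factor $\mu$. Also, $\sum_Y|Y(\omega)|^2\le C\mu^{n-2}$. By linearity in $Y$,
$$
\sum_Y|v_Y|^2\le C\mu^{n-2}e^{-2\mu t},\qquad \sum_Y|\nabla(u_Y^2-u_Y^1)|^2\le C\mu^{n-1}e^{2\mu t}. \tag{3.3}
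$$
In the same way, $u_Y^j$, $v_Y$ and their gradients are bounded by a fixed power of $\mu$ times $e^{\mu t}$ and $e^{-\mu t}$, respectively.

### 3.2. Comparison of the two equations

Let $\mathcal P_k^j$ be the space of solutions of $L_j$ on the cylinder that are bounded at $-\infty$ and $O(e^{\mu_kt})$ at $+\infty$. Set $\mathcal P_0^j=\{0\}$.

A solution bounded at both ends is $O(e^{-\mu_1|t|})$. It corresponds to a Lipschitz solution on $\overline\Omega$, and hence is zero. Therefore the coefficient $c_k(u)$ of $e^{\mu_kt}$ at $+\infty$ defines an injection $\mathcal P_k^j/\mathcal P_{k-1}^j\to E_k$.

This map is also onto. To see this, replace $V_j$ by $V_j1_{\{t>t_1\}}$ with $t_1$ large. The construction of Section 3.1 then gives solutions $u$ on $\{t>t_1\}$ whose coefficient at $+\infty$ is a small linear perturbation of $Y$. That coefficient can thus be prescribed. If $\chi$ is a cutoff supported in $\{t>t_1\}$ and equal to $1$ for large $t$, then $\chi u-G_jL_j(\chi u)\in\mathcal P_k^j$ has the same coefficient.

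**Proposition 3.1.** *Let $(A,B)$ be matched, $a\in A$ and $b\in B$. For each $u\in\mathcal P_k^1$ there is a unique $Tu\in\mathcal P_k^2$ with $\partial_\nu Tu=\partial_\nu u$ on $B\setminus\{b\}$. It satisfies $c_k(Tu)=c_k(u)$. For $k>k_0$ we have $Tu_Y^1=u_Y^2$.*

*Proof.* Given $g\in C_0^\infty(B\setminus\{b\})$, let $w_j$ solve the Dirichlet problem for $L_j$ with data $g$. The functions $w_1,w_2$ have the same Cauchy data near $a$. By Proposition 2.2 they have the same leading term $e^{-\mu_lt}Y'$ at $+\infty$. We put $l=\infty$ if there is none.

For $u\in\mathcal P_k^j$, Green's formula gives
$$
\int_Bg\,\partial_\nu u=-\lim_{t\to+\infty}\int_{S_+}(w_j\partial_tu-u\partial_tw_j)\,d\omega. \tag{3.4}
$$
The right side is zero if $k<l$, and equals $-2\mu_k\int c_k(u)Y'$ if $k=l$. Hence $g$ annihilates the Neumann data of $\mathcal P_k^j$ exactly when $l>k$. This condition does not depend on $j$. The two finite-dimensional spaces of Neumann data therefore coincide, and unique continuation defines $T$.

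By unique continuation again, every linear functional on $\mathcal P_k^1$ is given by some $g$. Taking the functionals that vanish on $\mathcal P_{k-1}^1$, we see that every nonzero $Y'\in E_k$ occurs. Now (3.4) gives $c_k(Tu)=c_k(u)$.

Finally, $Tu_Y^1$ has leading term $e^{\mu_kt}Y$ at $-\infty$, by Proposition 2.2. It equals $u_Y^2$ by the uniqueness statement in Section 3.1. $\square$

### 3.3. The mixed kernel

**Proposition 3.2.** *Let $(A,B)$ be matched, $a\in A$ and $b\in B$. There is a function $K_{ab}(x,y)$, defined for $x,y\in\overline\Omega\setminus\{a,b\}$ with $\delta=t_{ab}(x)-t_{ab}(y)>0$, that is a solution of $L_1$ in $x$ and of $L_2$ in $y$. It satisfies*
$$
\partial_{\nu_y}K_{ab}=\partial_{\nu_y}G_1\quad(y\in B),\qquad \partial_{\nu_x}K_{ab}=\partial_{\nu_x}G_2\quad(x\in A). \tag{3.5}
$$
*If $y\in\partial\Omega$ and $x,y$ stay away from $a,b$, then*
$$
|\partial_{\nu_y}(K_{ab}-G_1)(x,y)|\le C\delta^{3/2-n}. \tag{3.6}
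$$
*The kernels belonging to different pairs in $A\times B$ agree wherever both are defined.*

*Proof.* We first expand $G_1$. For $k\ge k_0$, let $G^{(k)}=(I+R_kV_1)^{-1}R_k$, acting on $L^2$ functions of compact support. The resolvent identity and (2.1) give, for $k>k_0$,
$$
\begin{aligned}
(G^{(k-1)}-G^{(k)})g&=(I+R_kV_1)^{-1}(R_{k-1}-R_k)(I+V_1R_{k-1})^{-1}g\\
&=-\frac1{2\mu_k}\sum_Yu_Y^1\int v_Yg .
\end{aligned}
$$

Since $(G_1-G^{(k_0)})g\in\mathcal P_{k_0}^1$, it equals $\sum_iu_i\int v_ig$ for a basis $u_i$ of that space and certain $v_i\in L^2_{\rm loc}$. Both $G_1$ and $G^{(k_0)}$ are left inverses of $L_1$ on compactly supported functions in $H^2\cap H_0^1$. So the $v_i$ are solutions of $L_1$.

If $g$ is supported in $\{t>s\}$, then $G^{(k)}g(t)\to0$ as $k\to\infty$ for $t<s$, by (2.2). Consequently, for $t(y)<t(x)$,
$$
G_1(x,y)=\sum_iv_i(x)u_i(y)-\sum_{k>k_0}\frac1{2\mu_k}\sum_Yv_Y(x)u_Y^1(y).
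$$

Define $K_{ab}$ by replacing $u_i$ with $Tu_i$ and $u_Y^1$ with $u_Y^2$. Both series converge locally uniformly, with first derivatives in each variable. Proposition 3.1 gives the first identity in (3.5).

For the second identity, fix $x\in A$. Both sides are solutions of $L_2$ in $y$ on $\{t(y)<t(x)\}$. Their Neumann data on $B$ are $N_1(x,y)$ and $N_2(x,y)$, so the two sides agree. By (3.3), the left side of (3.6) is at most $C+C\sum_k\mu_k^{n-5/2}e^{-\mu_k\delta}$. This proves (3.6).

It suffices to prove compatibility for interior $x,y$. The level sets of $t_{ab}$ are spheres or planes orthogonal to $\partial\Omega$. Thus its sublevel and superlevel sets are hyperbolic half-spaces, and their intersections are connected.

For fixed $y$, the kernels $K_{ab}$ and $K_{ab'}$ have equal Cauchy data in $x$ near $a$, so they agree. For fixed $x$, the kernels $K_{ab}$ and $K_{a'b}$ have equal Cauchy data in $y$ near $b$, so they also agree. Finally,
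$$
t_{ab}+t_{a'b'}=t_{ab'}+t_{a'b}. \tag{3.7}
$$
A point in the domains of $K_{ab}$ and $K_{a'b'}$ therefore lies in the domain of $K_{ab'}$ or of $K_{a'b}$. That kernel agrees with both. $\square$

## 4. Proof of Theorem 1.1

Call an affine function $\ell\not\equiv0$ *separating* for $(A,B)$ if $\ell\le0$ on $A$ and $\ell\ge0$ on $B$. Since $A$ and $B$ are nonempty and open in the sphere, both inequalities are then strict.

The first step is to enlarge a matched pair.

**Proposition 4.1.** *Let $(A,B)$ be matched and $y\in\partial\Omega$. Suppose that $\ell(y)>0$ for every separating $\ell$. Then $N_1(x,y)=N_2(x,y)$ for all $x\in A\setminus\{y\}$.*

*Proof.* The affine functions of norm one with $\ell(y)\le0$ form a compact set, and none of them is separating. Hence there are finite nonempty sets $A_0\subset A\setminus\{y\}$ and $B_0\subset B\setminus\{y\}$ such that
$$
\|\ell\|\le C\big(\max_{A_0}\ell_++\max_{B_0}\ell_-\big)\qquad\text{whenever }\ell(y)\le0. \tag{4.1}
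$$

Take $x\in\overline\Omega\setminus\{y\}$, and let $x'$ be its component orthogonal to $y$. Put
$$\rho(p)=\frac{|x-p|^2}{|y-p|^2},\qquad \kappa=\max_{B_0}\rho.$$
On the sphere, $\kappa|y-p|^2-|x-p|^2$ is the restriction of an affine function $\ell$. It is nonnegative on $B_0$, has gradient $2(x-\kappa y)$, and satisfies $\ell(y)=-|x-y|^2$.

By (4.1), some $a\in A_0$ satisfies $\kappa-\rho(a)\ge c(|x'|+|x-y|^2)$. Choose $b\in B_0$ with $\rho(b)=\kappa$. As $\kappa$ is bounded above,
$$
t_{ab}(x)-t_{ab}(y)=\frac12\log\frac{\rho(b)}{\rho(a)}\ge c\big(|x'|+|x-y|^2\big). \tag{4.2}
$$
If $a=x$, we move $a$ slightly within $A$.

By Proposition 3.2, the functions $\partial_{\nu_y}K_{ab}(\cdot,y)$ combine into a solution $h$ of $L_1$ on $\overline\Omega\setminus\{y\}$. Its Neumann data on $A\setminus\{y\}$ are $N_2(\cdot,y)$. Put $d=h-\partial_{\nu_y}G_1(\cdot,y)$. Near $y$, (3.6) and (4.2) give $|d(x)|\le C|x'|^{3/2-n}$. Hence
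$$\int_{|x-y|<2r}|d|\,dx\le Cr^{3/2}.$$

Let $g\in C_0^\infty(\Omega)$. The function $\phi=G_1g$ is Lipschitz and vanishes at $y$. Let $\chi_r$ be a standard cutoff, zero for $|x-y|<r$ and one for $|x-y|>2r$. For small $r$,
$$
0=\int d\,L_1(\chi_r\phi)\,dx=\int d\,g\,dx+O(r^{-1}r^{3/2}).
$$
Thus $d=0$, and the proposition follows. $\square$

The second step treats sets that touch.

**Proposition 4.2.** *Let $(A,B)$ be matched. Suppose that $B$ has $C^1$ boundary and that there is a point $p\in\overline A\cap\partial B$. Then $q_1=q_2$.*

*Proof.* Fix $a\in A$ and $b\in B$. Extend $F=\int(V_1-V_2)\,dt$ evenly in $\omega_n$. Proposition 3.1 and (3.2) imply
$$
\int_{S^{n-1}}F|Y|^2\,d\omega=O(k^{-1}\|Y\|^2),\qquad Y\in E_k. \tag{4.3}
$$

Let $P$ be a plane spanned by orthonormal vectors $e,e'$, and assume $P$ differs from its mirror image in $\{z_n=0\}$. Let $Z_k$ be the function $((e+ie')\cdot\omega)^k$, normalized in $L^2(S^{n-1})$, and let $Z_k^*$ be its mirror image. Take $Y=Z_k-Z_k^*$.

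The measures $|Z_k|^2d\omega$ converge to the uniform probability measure on $P\cap S^{n-1}$. Also $Z_kZ_k^*\to0$ in $L^1$, since the two circles share at most two points. For continuous $F$, the left side of (4.3) therefore tends to twice the mean of $F$ on $P\cap S^{n-1}$.

By rotation invariance, the maps from $F$ to this left side are uniformly bounded from $L^1(S^{n-1})$ to $L^1(dP)$. So for our $F$ the convergence holds in $L^1(dP)$. We conclude that $F$ has mean zero on almost every great circle.

Let $f_a$ be the potential corresponding to $q_1-q_2$ in the half-space coordinates $z$, extended evenly. Since $F(\omega)=\int_0^\infty f_a(r\omega)\,r\,dr$, we obtain
$$
\int_Pf_a=0\quad\text{for almost every two-plane }P\text{ through the image of }b. \tag{4.4}
$$

Now choose half-space coordinates with $p=\infty$. Let $f$ be the corresponding even potential, so that $|f|\le C(1+|z|)^{-4}$. Let $a\to p$ within $A$. The Möbius maps of the half-space that fix $b$ and send $a$ to $\infty$ can be chosen to tend to the identity. Then $f_a\to f$ in $L^1_{\rm loc}$, with the uniform bound $C(1+|z|)^{-4}$. Hence $f_a\to f$ in $L^1(|z-b|^{2-n}dz)$. This norm controls the $L^1(dP)$ norm of the plane integrals. So (4.4) holds for $f$ and every $b\in B$.

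In these coordinates $B$ is a subset of $\mathbb R^{n-1}$. Almost every direction in $\mathbb R^{n-1}$ has the property that all lines in that direction meet $B$. Indeed, such lines correspond to circles that cross $\partial B$ transversally at $p$. Hence almost every affine two-plane meets $B$.

By Fubini's theorem, the two-plane transform of $f$ vanishes almost everywhere. Any mollification of $f$ is integrable on each affine three-space and has zero Radon transform there. Thus $f=0$. $\square$

The next proposition supplies the counterexample.

**Proposition 4.3.** *The conclusion of Theorem 1.1(ii) holds for the caps $\Gamma_D=\{x_1<-c\}$ and $\Gamma_N=\{x_1>c\}$, where $0<c<1$.*

*Proof.* By stereographic projection we may work on the hemisphere
$$\{(X_0,X_1,\rho\,\omega)\in S^n:\ X_0>0\},\qquad \rho\ge0,\quad \omega\in S^{n-2},$$
with the operator $\Delta_{S^n}-\kappa+Q$, where $\kappa=n(n-2)/4$. Introduce sphero-conal coordinates $-c<\alpha<c<\beta<1$ by
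$$
X_1=\frac{\alpha\beta}c,\qquad X_0^2=\frac{(c^2-\alpha^2)(\beta^2-c^2)}{c^2(1-c^2)},\qquad \rho^2=\frac{(1-\alpha^2)(1-\beta^2)}{1-c^2}.
$$
The caps are the faces $\alpha=\pm c$. The band between them is $\beta=c$, and the axis $\rho=0$ is $\beta=1$.

Define $t\in(-l,l)$ and $s\in(0,s_1)$ by
$$
dt=\frac{d\alpha}{\sqrt{(c^2-\alpha^2)(1-\alpha^2)}},\qquad ds=\frac{d\beta}{\sqrt{(\beta^2-c^2)(1-\beta^2)}}.
$$
The metric becomes $(\beta^2-\alpha^2)(dt^2+ds^2)+\rho^2d\omega^2$. Note that
$$
\frac{\beta^2-\alpha^2}{\rho^2}=h(\beta)-h(\alpha),\qquad h(r)=\frac{1-c^2}{1-r^2}.
$$

Take a small real function $\varphi\in C_0^\infty(-c,c)$ that is not even, and set
$$Q=\frac{\varphi(\alpha)}{\beta^2-\alpha^2}.$$
The numbers $\alpha^2,\beta^2$ are the roots of a quadratic with smooth coefficients. They are distinct except on the edges of the caps. So $\beta$ and $\alpha=cX_1/\beta$ are smooth elsewhere. It follows that $Q$ is smooth on the closed hemisphere and vanishes near the closed caps.

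Put $m(r)=(1-r^2)^{(n-2)/2}$ and consider the form
$$
\int\big(|\psi_s|^2+h(\beta)|\nabla_\omega\psi|^2+\kappa\beta^2|\psi|^2\big)m(\beta)\,ds\,d\omega,\qquad \psi|_{s=0}=0 .
$$
Since $\sqrt{1-\beta^2}$ is comparable to $s_1-s$, this form is equivalent to the squared $H_0^1$ norm on a ball in $\mathbb R^{n-1}$. It has a complete system of real eigenfunctions $\psi_i$, orthonormal for $m(\beta)\,ds\,d\omega$, with eigenvalues $\lambda_i$. We may also require $-\Delta_\omega\psi_i=\nu_i\psi_i$.

Functions $y(t)\psi_i$ with smooth $y$ belong to $H^1$ of the hemisphere, because the axis has codimension $n-1\ge2$ and so has zero capacity. Up to a constant factor, the energy form of our operator satisfies
$$
\mathcal E(y\psi_i,\tilde y\psi_k)=\delta_{ik}\int_{-l}^l\Big(y'\tilde y'+\big(\lambda_i-\nu_ih(\alpha)-\kappa\alpha^2-\varphi(\alpha)\big)y\tilde y\Big)m(\alpha)\,dt.
$$
For small $\varphi$, the form $\mathcal E$ is coercive. The Dirichlet problem with data $\psi_i$ on $\Gamma_D$ and zero elsewhere is then solved by a function $y_i(t)\psi_i$.

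Let $\mathcal R$ denote composition with the reflection $X_1\mapsto-X_1$, that is, $t\mapsto-t$. We have shown that the bilinear form $\langle\Lambda_Qf,\mathcal Rg\rangle$ on functions supported in $\Gamma_D$ is diagonal in the basis $\psi_i$. Expansions of functions in $C_0^\infty(\Gamma_D)$ converge in the form norm, so this bilinear form is symmetric. Since $\Lambda_Q$ is symmetric too,
$$
\langle\Lambda_{\mathcal RQ}f,\mathcal Rg\rangle=\langle\Lambda_Q\mathcal Rf,g\rangle=\langle\Lambda_Qg,\mathcal Rf\rangle=\langle\Lambda_Qf,\mathcal Rg\rangle
$$
for all $f,g\in C_0^\infty(\Gamma_D)$. Thus the distinct potentials $Q$ and $\mathcal RQ$ have the same data. $\square$

**Completion of the proof of Theorem 1.1.** In case (ii), the two sets lie in disjoint closed caps. A Möbius map of the ball puts these caps in symmetric position, and Proposition 4.3 applies.

Consider case (i). If $N_1=N_2$ off the diagonal of $\Gamma\times\Gamma$ for some nonempty open $\Gamma$, we can apply Proposition 4.2 to two externally tangent caps in $\Gamma$. This settles overlapping sets. We may therefore assume that the two sets form a matched pair $(A,B)$.

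If there is no separating function, Proposition 4.1 applies to every $y$, and we can take $\Gamma=A$ above. This covers the case $\operatorname{conv}A\cap\operatorname{conv}B\ne\emptyset$.

It remains to treat the case where $A$ has $C^1$ boundary, the closed convex hulls meet, and a separating function $\ell$ exists. If $\overline A\cap\overline B\neq\emptyset$, Proposition 4.2 applies with the sets interchanged.

Otherwise, write a common point of the two hulls as a convex combination, with positive weights, of points $a_i\in\overline A$, and also of points $b_i\in\overline B$. Every separating function vanishes at $a_1$ and $b_1$. In particular, $a_1\in\partial A$. Every separating function also vanishes on the affine tangent space of $\partial A$ at $a_1$, since its restriction to $\partial A$ has a maximum there.

That tangent space has dimension $n-2$ and meets the sphere only at $a_1$. Together with $b_1$ it spans a hyperplane. So $\ell$ is unique up to a positive factor. By Proposition 4.1, the set $A$ is matched with the whole cap $\{\ell>0\}$. The boundary of this cap contains $a_1$, and Proposition 4.2 gives $q_1=q_2$. $\blacksquare$

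**Proof of Corollary 1.1.** Put $q=-\Delta\sqrt\gamma/\sqrt\gamma$. This potential is admissible, and off the diagonal the kernel of $\Lambda^\gamma$ is that of $\sqrt\gamma\,\Lambda_q\sqrt\gamma$. The proof above used only off-diagonal values, so $q_1=q_2$ in case (i). Then $\sqrt{\gamma_1}$ and $\sqrt{\gamma_2}$ solve the same Dirichlet problem and are equal.

In case (ii), take $\gamma_j=w_j^2$, where $L_jw_j=0$ and $w_j=1$ on $\partial\Omega$. $\blacksquare$

## 5. Proof of Theorem 1.2

Rescale to $\Omega_s=(\Omega-p)/s$. After a rotation, $\overline{\Omega_s}$ converges as $s\to0$ to
$$\mathcal H=\{x_n\ge0\}\cup\{\infty\}.$$
The convergence is smooth on bounded sets, while the rest of $\Omega$ collapses to the point $\infty$. The balls $U_m$ now have centers $me$ and radius $\eta$. We use the weights (1.2) with $a,b\in\{x_n=0\}$, and put $t_{ab}(\infty)=0$.

We need a three-spheres inequality with an almost sharp exponent. Fix $t=t_{ab}$, and write $\|w\|_r$ for the norm in $L^2(\Omega_s\cap\{t<r\})$.

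**Proposition 5.1.** *Let $t_0<t_1<t_2$ and $(t_1-t_0)/(t_2-t_0)<\theta<1$. There is $s_0$ such that, for $s<s_0$ and any admissible potential on $\Omega_s$, solutions in $\{t<t_2\}$ satisfy*
$$\|w\|_{t_1}\le C\|w\|_{t_0}^{1-\theta}\|w\|_{t_2}^\theta.$$
*The constant $C$ may depend on $s$ and on the potential.*

*Proof.* Suppose this fails along a sequence $s\to0$. For each such $s$, there are solutions $w_m$ and numbers $\tau_m\to\infty$ with
$$\|w_m\|_{t_2}=1,\qquad \|w_m\|_{t_0}\le e^{-\tau_m},\qquad \|w_m\|_{t_1}\ge e^{-(1-\theta)\tau_m}.$$
On $\{t<t_2\}$ define
$$
\Phi_s(x)=\inf_{r>0}\limsup_{m\to\infty}\frac1{\tau_m}\log\|w_m\|_{L^2(\Omega_s\cap\{|\cdot-x|<r\})},\qquad \Phi(x)=\limsup_{s\to0,\ x'\to x}\Phi_s(x').
$$
Extend $\Phi$ evenly in $x_n$. It is upper semicontinuous and nonpositive. It is at most $-1$ on $\{t<t_0\}$, and at least $\theta-1$ somewhere in $\{t\le t_1\}$.

Call a smooth function $\Psi$ a *barrier* at a point if $\nabla\Psi\ne0$ there and its Hessian has negative trace on every two-plane containing $\nabla\Psi$. This is Hörmander's condition for the weight $-\Psi$, and it is conformally invariant.

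For a barrier, the Carleman estimate
$$\tau^3\|e^{-\tau\Psi}v\|^2\le C\|e^{-\tau\Psi}Lv\|^2$$
holds for large $\tau$ and for $v$ supported in a fixed small ball [Ho, Section 28.2]. It holds for all operators $L$ with bounded lower-order coefficients whose principal coefficients are sufficiently close to those of $\Delta$ in the Lipschitz norm. Near the boundary, odd reflection in boundary normal coordinates gives such an operator when $s$ is small.

Apply the estimate to cutoffs of $w_m$, let $m\to\infty$, and then let $s\to0$. This excludes strict local maxima of $\Phi-\Psi$. Adding a quartic term to $\Psi$ excludes nonstrict ones too. We obtain:

(a) $\Phi-\Psi$ has no finite local maximum at a point of $\mathbb R^n$ where $\Psi$ is a barrier.

Let $G$ be the Dirichlet inverse of the equation on $\Omega_s$. The formula $\chi w=GL(\chi w)$ bounds $w$ outside a large annulus by its norm on that annulus. Hence:

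(b) If $t_2>0$, then $\Phi(\infty)$ is at most the maximum of $\Phi$ on any sufficiently large sphere with a fixed center.

Choose $t_0'<t_0$ and $t_2'<t_2$ close to $t_0$ and $t_2$. Choose $h$ with $h'>0>h''$ and
$$h(t_0')>-1,\qquad h(t_2')>0,\qquad h(t_1)<\theta-1.$$
Then $\Phi-h(t)$ has a positive interior maximum on $\{t_0'\le t\le t_2'\}$. The function $h(t)$ is a barrier, as one checks for $t=\log|x|$. By (a), the maximum is attained at $\infty$. The same holds for $h(t)\pm\varepsilon t$ with small $\varepsilon$.

Invert about the midpoint of $a$ and $b$, and rotate. We obtain coordinates $z$ in which $\infty$ is the origin and $t=z_1(c+O(|z|))$ with $c>0$. Near the origin,
$$\Phi-\Phi(0)\le\min(\alpha z_1,\beta z_1)\qquad\text{for some }\alpha>\beta>0.$$
Put
$$\Phi_0(z)=\limsup_{r\to0,\ z'\to z}\frac{\Phi(rz')-\Phi(0)}r.$$
This function is upper semicontinuous and homogeneous of degree one. It obeys the same upper bound and satisfies (a) off the origin. By (b), the set $Z=\{|z|=1:\Phi_0(z)\ge0\}$ is nonempty.

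Testing with $\frac12(\alpha+\beta)z_1-z_1^2$ shows that $\Phi_0<0$ at nonzero points with $z_1=0$. Thus $Z\subset\{z_1>0\}$. For small $\varepsilon>0$ and $\varepsilon'\in\{0,\varepsilon/2\}$, we can therefore choose $\lambda$ so that
$$\Psi=\lambda z_1+\varepsilon'z_2-\varepsilon|z|$$
majorizes $\Phi_0$ on $\{z_1\ge0\}$ and touches it at a unit vector $\hat z$ with $\hat z_1>0$.

The Hessian of $\Psi$ has negative trace on every two-plane. So (a) forces $\nabla\Psi(\hat z)=0$, which means $\Psi=\varepsilon(z\cdot\hat z-|z|)$. It follows that $Z=\{\hat z\}$ and $\hat z_2=\varepsilon'/\varepsilon$. The two values of $\varepsilon'$ give a contradiction. $\square$

**Completion of the proof of Theorem 1.2.** Let $A$ and $B$ be the intersections of $\{x_n=0\}$ with $U_1\cup U_3$ and $U_2\cup U_4$, respectively. Fix concentric open balls $Q\Subset Q'\Subset U_1\cap\{x_n>0\}$.

*Step 1: choice of poles.* For $y\in\overline Q$ and $x\in\mathcal H\setminus Q'$, some $(a,b)\in A\times B$ satisfies $t_{ab}(x)>t_{ab}(y)$.

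Otherwise, for some $\kappa$, the polynomial $\kappa|y-\xi|^2-|x-\xi|^2$ in $\xi\in\mathbb R^{n-1}$ would be nonpositive on $A$ and nonnegative on $B$. For $x=\infty$, replace its last term by $1$. A nonzero quadratic cannot alternate in sign on four intervals. So the polynomial vanishes on all lines parallel to $e$ through the patches, and hence identically. This forces $x=y$.

By compactness, finite sets $A_0\subset A$ and $B_0\subset B$ suffice, with a margin $t_{ab}(x)-t_{ab}(y)>3\varepsilon$ for some $\varepsilon\in(0,1)$. For small $s$ the same holds for $x\in\overline{\Omega_s}\setminus Q'$. We include a point of $U_1$ in $A_0$.

Write $U_a,U_b$ for the balls containing $a,b$. Take $M$ so large that, for all pairs in $A_0\times B_0$,
$$\{t_{ab}\ge M-1\}\subset U_a,\qquad \{t_{ab}\le1-M\}\subset U_b,\qquad |t_{ab}|<M-5\ \text{ on }\overline Q.$$

*Step 2: the mixed kernel.* Fix such a pair. Since the potentials agree in the four balls, (1.1) and unique continuation in each variable give $G_1=G_2$ on $U_a\times U_b$.

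Let $\mathcal X$ be the Hilbert space of $L^2$ solutions of $L_1$ in $\{t<M\}$. Choose a cutoff $\chi$ supported in $\{t<M\}$ and equal to $1$ on $\{t\le M-1\}$. For $u\in\mathcal X$ put
$$Tu=G_2L_1(\chi u)+(1-\chi)u.$$
Then $Tu$ is a solution of $L_2$ in $\{t<M\}$, with $\|Tu\|_M\le C\|u\|_M$ and $Tu=u$ on $U_b$. Also $TG_1g=G_2g$ when $g$ is supported in $\{t>M\}$.

The restriction from $\mathcal X$ to $L^2(\{t<-M\})$ is compact and injective. Let $e_k$ be an orthonormal basis of singular vectors, with singular values $\sigma_k$. This restriction factors through arbitrarily many intermediate restrictions, each of which gains a derivative. Hence $\sum\sigma_k^\delta<\infty$ for every $\delta>0$.

Put $v_k=\sigma_k^{-2}G_1(1_{\{t<-M\}}\overline{e_k})$. For $g$ supported in $\{t>M\}$ we have $(G_1g,e_k)_{\mathcal X}=\int v_kg$. Thus $v_k$ has norm $O(1)$ on $\{t>M\}$, and norm $O(\sigma_k^{-1})$ on $\Omega_s$.

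Apply Proposition 5.1 to $t$ and to $-t$, on a fine finite grid of intermediate levels. For small $s$ and $|r|\le M-1$ we get
$$
\|Te_k\|_{L^2(t<r)}\le C\sigma_k^{(M-r-\varepsilon/2)/(2M)},\qquad \|v_k\|_{L^2(t>r)}\le C\sigma_k^{-(M-r+\varepsilon/2)/(2M)}.
$$
Therefore
$$K_{ab}(x,y)=\sum_kv_k(x)\,Te_k(y)$$
converges locally uniformly where $t(x)>t(y)+\varepsilon$, $t(y)<M-2$ and $t(x)>2-M$. It is a solution of $L_1$ in $x$ and of $L_2$ in $y$. It equals $G_2$ when $t(x)>M$. When $t(y)<-M$, it equals $G_1$ for all $x$ in the component of its domain that reaches $\{t>M\}$.

*Step 3: gluing.* Fix $y\in Q$. We claim that for small $s$ the functions $K_{ab}(\cdot,y)$ agree on the overlaps of the sets $\{t_{ab}>t_{ab}(y)+3\varepsilon\}$.

In $\mathcal H$, the intersection of two closed superlevel sets with a common pole $a$ is connected. So is the intersection of two closed sublevel sets with a common pole $b$. For small $s$, points of the corresponding intersection in $\Omega_s$ can be joined to the region near the common pole after relaxing both levels by $\varepsilon$. This follows from the convergence of $\Omega_s$ and from the connectedness of its part outside a fixed large ball. The compatibility argument of Proposition 3.2, including (3.7), now proves the claim.

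We obtain a solution $K(\cdot,y)$ of $L_1$ on $\overline{\Omega_s}\setminus\overline{Q'}$. It equals $G_2(\cdot,y)$ near the chosen pole in $U_1$, and hence throughout $(\Omega_s\cap U_1)\setminus\overline{Q'}$. Extend it by $G_2(\cdot,y)$ in $\overline{Q'}$. The extension satisfies $L_1K=\delta_y$ and vanishes on $\partial\Omega_s$. It is therefore $G_1(\cdot,y)$.

Thus $G_1=G_2$ on $U_1\times Q$, and on $U_1\times U_1$ by unique continuation. For $F\in C_0^\infty(U_1)$, the functions $F-G_jL_jF$ solve the two Dirichlet problems with data $F|_{\partial\Omega_s}$, and they agree in $U_1$. So the local Dirichlet-to-Neumann maps on $\partial\Omega_s\cap U_1$ coincide. The result of [CFKU] quoted in the introduction gives $q_1=q_2$. $\blacksquare$
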